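\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\DeclareMathOperator{\hgt}{ht}

\title{On the digits of P-recursive sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{P-recursive sequences, nonzero digits, digit changes, heights}
\subjclass[2020]{11A63, 11B37, 11G50}

\begin{document}

\begin{abstract}
Fix a base $b\ge2$, and let $L_b(m)$ be the least number of terms $\pm b^a$ with sum $m$. We determine which P-recursive integer sequences can be sparse in base $b$. For every such sequence, either some subsequence along an arithmetic progression is eventually of the form
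$$
u_{qn+r}=\sum_iP_i(n)b^{k_in}
$$
with polynomials $P_i$, or there is $c>0$ such that
$$
L_b(u_n)\ge n^c
$$
for almost all $n$. In the first case, a fixed multiple of the subsequence needs only $O(\log n)$ terms. No assumption is made on the order of the recurrence, its characteristic roots or the growth of the sequence. For blocks of consecutive terms we obtain a power saving in the exceptional set, and we also treat the leading digits of real solutions. The proof combines a height estimate for solutions on short intervals with a branching argument over many scales.
\end{abstract}

\maketitle

\section{Introduction}

Senge and Straus \cite{SS} proved that, for multiplicatively independent integers $a,b\ge2$, the number of nonzero digits of $a^n$ in base $b$ tends to infinity. Stewart \cite{Stewart} gave the effective lower bound $\gg\log n/\log\log n$ and extended it to a class of linear recurrence sequences with a dominant root.

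The same question has been studied for many sequences from combinatorics. Luca \cite{Luca} showed that $n!$ has $\gg\log n$ nonzero digits, and Sanna \cite{Sanna} gained a factor $\log\log\log n$. Luca and Shparlinski \cite{LS1,LS2} obtained fractional powers of $\log n$, for almost all $n$, for the central binomial coefficients and the Catalan, Ap\'ery, Motzkin and Schr\"oder numbers. Knopfmacher and Luca \cite{KL} reached $\log n/\log\log n$ for a family of binomial sums, again for almost all $n$. Cilleruelo, Luca, Ru\'e and Zumalac\'arregui \cite{CLRZ} proved bounds of logarithmic size for sequences of regular growth.

The named sequences are all \emph{P-recursive} \cite{Stanley}. This means that, for all large $n$,
\begin{equation}\label{eq-rec}
a_0(n)u_n+a_1(n)u_{n+1}+\cdots+a_d(n)u_{n+d}=0,
\end{equation}
where $a_i\in\Z[x]$ and $a_0a_d\ne0$. These works lead to the problem of deciding which P-recursive integer sequences can have few nonzero digits.

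For an integer $m$, let $L_b(m)$ be the least number of terms in a representation
$$
m=\pm b^{e_1}\pm\cdots\pm b^{e_k},\qquad e_i\ge0.
$$
The number of nonzero digits of $|m|$ is at least $L_b(m)/(b-1)$. There is an evident family of sparse sequences. Suppose that, for all large $n$,
\begin{equation}\label{eq-sparse}
u_{qn+r}=\sum_{i=1}^sP_i(n)b^{k_in},\qquad P_i\in\Q[x],\quad k_i\in\Z_{\ge0},
\end{equation}
where the sum may be empty. If $D$ is a common denominator of the $P_i$, then $L_b(Du_{qn+r})=O(\log n)$. Our first result shows that this is the only obstruction, and that there is a gap between $\log n$ and a power of $n$.

\begin{theorem}\label{thm-main}
Let $(u_n)$ be a P-recursive sequence of integers and let $b\ge2$. The following are equivalent.
\begin{enumerate}
\item[(i)] No subsequence $(u_{qn+r})$, with $q\ge1$ and $r\ge0$, has the form \eqref{eq-sparse}.
\item[(ii)] There is $c>0$ such that, for every nonzero $Q\in\Z[x]$,
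$$
L_b\bigl(Q(n)u_n\bigr)\ge n^c
$$
for all $n$ outside a set of asymptotic density zero.
\end{enumerate}
\end{theorem}

Taking $Q=1$ gives $\gg n^c$ nonzero digits, and taking $Q=b-1$ gives $\gg n^c$ digit changes. Condition (i) holds in every base if no subsequence $(u_{qn+r})$ eventually satisfies a recurrence with constant coefficients. It also holds whenever
$$
u_n\sim C\,(n!)^\mu\lambda^nn^\alpha,\qquad C\ne0,\quad\lambda>0,
$$
with $\mu\ne0$ or $\alpha\notin\Z_{\ge0}$. The main feature of the theorem, however, is that it needs no asymptotic information. The recurrence may be reducible, it may have several dominant roots, and its solutions may have different orders of growth.

For $d$ consecutive terms, a weaker hypothesis gives a smaller exceptional set.

\begin{theorem}\label{thm-block}
Let $(u_n)$ be a sequence of integers satisfying \eqref{eq-rec}. Suppose that there is no $q$ for which all the subsequences $(u_{qn+r})$, $0\le r<q$, have the form \eqref{eq-sparse}. Then, for some $c>0$,
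$$
\#\Bigl\{n\le N\ \Big|\ \max_{0\le i<d}L_b(u_{n+i})\le n^c\Bigr\}\ll N^{1-c}.
$$
\end{theorem}

Thus every P-recursive integer sequence satisfies either $L_b(Du_n)=O(\log n)$ for some $D\ge1$, or $\sum_{n\le N}L_b(u_n)\gg N^{1+c}$ for some $c>0$. Our exponent $c$ is small and depends on the sequence and the base. Under condition (i) one expects $L_b(u_n)\gg n$ for almost all $n$, and we do not prove this.

The method also applies to solutions with arbitrary real initial values, and it finds the digit changes near the beginning of the expansion.

\begin{theorem}\label{thm-real}
Suppose that \eqref{eq-rec} has no nonzero solution $\lambda^nR(n)$ with $\lambda\in\Qb^{\,*}$ and $R\in\Qb(x)$. Then there is $c>0$ with the following property. Let $(u_n)$ be a real solution which is not eventually zero, and let $0<\varepsilon\le1$. For all but $O(N^{1-c\varepsilon})$ integers $n\le N$, one of $u_n,\dots,u_{n+d-1}$ has at least $n^{c\varepsilon}$ digit changes among its first $n^\varepsilon$ significant digits in base $b$.
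\end{theorem}

The three proofs rest on one observation. A short group of digits with long periodic stretches on both sides behaves, for some time, as a rational solution of the recurrence on its own. We show that a nonzero rational solution cannot have small height at two distant times. Hence the group cannot stay short, and for most $n$ it contains two well separated parts. Repeating this at $\gg\log n$ scales produces a power of $n$. The picture is a discrete relative of Eggleston's theorem \cite{Eggleston} on the residual set of a packing by triangles.

Heights of a fixed P-recursive sequence were studied by Bell, Nguyen and Zannier \cite{BNZ}. We need an estimate which is local in $n$ and uniform over all solutions. Its proof uses the principle, familiar from P\'olya's work \cite{Polya}, that small differences of high order of an integer sequence must vanish. To pass from consecutive terms to single terms we use Szemer\'edi's theorem, as B\'ezivin \cite{Bezivin} and Methfessel \cite{Methfessel} did for the zeros of P-recursive sequences.

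Section~\ref{sec-height} contains the height estimate. Section~\ref{sec-branch} gives the branching argument and Theorem~\ref{thm-real}. Theorems~\ref{thm-main} and~\ref{thm-block} are proved in Section~\ref{sec-integer}.

\section{Preliminaries}

The base $b$ is fixed. We write $|\cdot|$ for the maximum norm of a vector and for the associated operator norm of a matrix. If $X$ is a rational number, vector or matrix whose entries have least common denominator $D$, put
$$
\hgt(X)=\log_b\max(D,|DX|).
$$
Then $\hgt(XY)\le\hgt(X)+\hgt(Y)$. The shift is denoted by $S$, so that $(Sz)_n=z_{n+1}$.

For $v\in\Z^d$, let $L_b(v)$ be the sum of the values of $L_b$ at the coordinates. On $\Z$ the function $L_b$ is subadditive and submultiplicative, and $L_b(m)\ll\log(2+|m|)$. Hence, for a matrix $G$ with entries in $\Z[x]$,
\begin{equation}\label{eq-weight}
L_b\bigl(G(n)v\bigr)\ll_GL_b(v)\log n\qquad(n\ge2).
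\end{equation}

An \emph{exponential polynomial} is a finite sum $\sum_\lambda\lambda^tZ_\lambda(t)$ with distinct nonzero $\lambda$ and nonzero polynomials $Z_\lambda$. Its order is $\sum_\lambda(1+\deg Z_\lambda)$. An exponential polynomial of order $k\ge1$ cannot vanish at $k$ consecutive integers.

We need the following consequence of Szemer\'edi's theorem \cite{Szemeredi}.

\begin{lemma}\label{lem-sz}
Let $E\subset\mathbb N$ have positive upper density and let $d\ge1$. For some $q\ge1$, the set of $n$ with $n,n+q,\dots,n+(d-1)q\in E$ has positive upper density.
\end{lemma}

\begin{proof}
Let $\alpha$ be the upper density of $E$. By Szemer\'edi's theorem, there is $L$ such that any $\alpha L/2$ or more of $L$ consecutive integers include a progression of length $d$. The intervals $[jL,(j+1)L)$ contain this many elements of $E$ for a set of $j$ of positive upper density. There are at most $L$ possible common differences.
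\end{proof}

We also use a standard fact about the absolute logarithmic Weil height $h_{\mathrm W}$.

\begin{lemma}\label{lem-weil}
If $\lambda\in\Qb^{\,*}$ and $b$ are multiplicatively independent, then $h_{\mathrm W}(b^s\lambda^T)\gg|T|$ for all $s,T\in\Z$.
\end{lemma}

\begin{proof}
Choose a finite set of places of $\Q(\lambda)$, including the infinite ones, outside which $b$ and $\lambda$ are units. The logarithmic embedding of the corresponding unit group has discrete image, and its kernel consists of roots of unity \cite[Section~1.5]{BG}. The images of $b$ and $\lambda$ are therefore linearly independent over $\mathbb R$. The height is a constant multiple of the $\ell^1$ norm of the image.
\end{proof}

\section{A height estimate on short intervals}\label{sec-height}

Let $A\in\mathrm{GL}_d(\Q(x))$, and consider the system $v_{n+1}=A(n)v_n$ for large $n$. Write $A(m,n)$ for its transition matrices, so that $v_m=A(m,n)v_n$ for every solution. For a nonzero $Q\in\Z[x]$, the transition matrices for the vectors $Q(n)v_n$ are
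$$
A_Q(m,n)=\frac{Q(m)}{Q(n)}A(m,n).
$$

An \emph{exponential solution} is a pair $\lambda\in\Qb^{\,*}$, $R\in\Qb(x)^d\setminus\{0\}$ with
$$
\lambda R(x+1)=A(x)R(x).
$$
We say that $A$ is of \emph{type I} if it has no exponential solution. It is of \emph{type II} if it is constant, its characteristic polynomial is irreducible over $\Q$, and it has an eigenvalue multiplicatively independent of $b$. Throughout,
$$
\tau=\lceil(\log N)^2\rceil.
$$

\begin{proposition}\label{prop-height}
Let $A$ be of type I or II. There are $\gamma,\delta\in(0,1)$, depending only on $A$ and $b$, with the following property. For every nonzero $Q\in\Z[x]$ and all sufficiently large $N$, there is a positive integer $\Lambda$ such that, for $m,n\in[N,2N]$,
\begin{equation}\label{eq-upper}
\hgt\bigl(A_Q(m,n)\bigr)\le\Lambda\max(|m-n|,\tau).
\end{equation}
If also $\tau\le m-n\le N^\delta$, then
\begin{equation}\label{eq-lower}
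\hgt(w)+\hgt\bigl(b^sA_Q(m,n)w\bigr)\ge\gamma\Lambda(m-n)
\end{equation}
for all $w\in\Q^d\setminus\{0\}$ and $s\in\Z$.
\end{proposition}

\subsection{Denominators between two times}

Choose a nonconstant $f\in\Z[x]$ such that $fA$ and $fA^{-1}$ have entries in $\Z[x]$. After multiplying $f$ by a power of its leading coefficient $a$, we may write
$$
f(x)=\prod_\rho a(x-\rho),
$$
where the roots are listed with multiplicity and each $a\rho$ is an algebraic integer. Let $H$ be an integer bounding all $|\rho-\rho'|$, and put
$$
F(x)=\prod_{|j|\le H}f(x+j).
$$
The next proof uses Erd\H{o}s's device of removing a factor of largest valuation, as in \cite{ES}.

\begin{lemma}\label{lem-gcd}
For $T\ge2$ there is a positive integer $J_T$ with $\log J_T\ll T\log T$ and the following properties. If $N$ is large, $N\le n<n+T\le2N$ and $0\le t\le T$, then
\begin{equation}\label{eq-gcd}
\gcd\Bigl(\prod_{0\le i<t}f(n+i),\ \prod_{t\le i<T}f(n+i)\Bigr)\quad\text{divides}\quad J_TF(n+t).
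\end{equation}
For every prime $p$, the $p$-adic valuation of $\prod_{0\le i<T}f(n+i)$ is $O(T\log T+\log N)$.
\end{lemma}

\begin{proof}
Let $J_T$ be the absolute value of the product of the nonzero numbers $a(j+\rho-\rho')$, over $|j|\le T$ and all ordered pairs from the list of roots. This product is a Galois invariant algebraic integer. Thus $J_T$ is a positive integer of the stated size.

Fix $p$ and extend the $p$-adic valuation to a valuation $\nu$ of $\Qb$. Among the algebraic integers
$$
\xi_{i,\rho}=a(n+i-\rho),\qquad0\le i<T,
$$
choose one, say $\xi$, of largest valuation. If $\xi_{i,\rho}\ne\xi$, then $\nu(\xi_{i,\rho})\le\nu(\xi_{i,\rho}-\xi)$. These differences occur at distinct places in the product defining $J_T$. So the factors different from $\xi$ have total valuation at most $\nu(J_T)$.

At most $\deg f$ factors equal $\xi$, and each has valuation $O(\log N)$. This proves the last assertion. The indices $i$ of these factors differ by at most $H$. If they all belong to the same product in \eqref{eq-gcd}, then the other product has valuation at most $\nu(J_T)$. Otherwise they all satisfy $|i-t|\le H$, and their total valuation is at most $\nu(F(n+t))$. This proves \eqref{eq-gcd}.
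\end{proof}

\subsection{Small integral solutions}

\begin{lemma}\label{lem-integral}
Let $B\in\mathrm{GL}_d(\Q(x))$ have no exponential solution. There is $\varepsilon>0$ such that the following holds for large $N$. Suppose that $n\in[N,2N]$ and $\tau\le T\le N^\varepsilon$, and that $z_0,\dots,z_T\in\Z^d\setminus\{0\}$ satisfy $z_{t+1}=B(n+t)z_t$. Then
$$
\max(|z_0|,|z_T|)>N^{\varepsilon T}.
$$
\end{lemma}

\begin{proof}
Put $r=d^2$. The $r+1$ matrices $B(x+j-1)\cdots B(x)$, $0\le j\le r$, are linearly dependent over $\Q(x)$. So there are $P_j\in\Z[x]$, not all zero and depending only on $B$, with
\begin{equation}\label{eq-scalar}
\sum_{j=0}^rP_j(n+t)z_{t+j}=0\qquad(0\le t\le T-r).
\end{equation}
Let $e=\max_j\deg P_j$, let $c_j$ be the coefficient of $x^e$ in $P_j$, and put
$$
\chi(X)=\sum_{j=0}^rc_jX^j,\qquad\varepsilon=\frac1{40r(e+1)}.
$$
Suppose that $|z_0|,|z_T|\le N^{\varepsilon T}$.

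We first bound the intermediate terms. Let $j_0=\deg\chi$. For $j\ne j_0$,
$$
\deg P_j+\varepsilon(j-j_0)\le e-\varepsilon.
$$
Choose $t^*$ maximizing $|z_t|N^{-\varepsilon t}$. If $r\le t^*\le T-r$, then \eqref{eq-scalar} at $t=t^*-j_0$ gives $N^e|z_{t^*}|\ll N^{e-\varepsilon}|z_{t^*}|$, which is impossible. Thus $t^*$ is within $r$ of an endpoint, and
\begin{equation}\label{eq-middle}
|z_t|\le N^{2\varepsilon T+O(1)}\le N^{3\varepsilon T}\qquad(0\le t\le T).
\end{equation}

Next we apply powers of $\chi(S)$, where $S$ acts on the variable $t$. Expanding \eqref{eq-scalar} in powers of $t$ gives
\begin{equation}\label{eq-expand}
n^e\chi(S)z=\sum_{j=0}^et^j\psi_j(S)z,
\end{equation}
where $\deg\psi_j\le r$ and the coefficients of $\psi_j$ are $O(N^{e-1})$. With $\theta=X\,\mathrm d/\mathrm dX$, every polynomial $g$ satisfies the operator identity
$$
g(S)\,t^j=\sum_{i=0}^j\binom jit^{j-i}(\theta^ig)(S).
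$$
For $i\le e$ and $k\le T$, the polynomial $\theta^i(\chi^{k+e})$ is $\chi^k$ times a polynomial of degree at most $re$ with coefficients $O(T^e)$. Put
$$
M_k=\max_{0\le t\le T-rk}\bigl|(\chi(S)^kz)_t\bigr|.
$$
If $r(k+e+1)\le T$, then applying $\chi(S)^{k+e}$ to \eqref{eq-expand} gives $M_{k+e+1}\ll T^{2e}N^{-1}M_k$. Since $T^{2e}\le N^{1/20}$, for large $N$ we get
$$
M_{k+e+1}\le N^{-1/2}M_k.
$$
Take $K=\lfloor T/(4r(e+1))\rfloor=\lfloor10\varepsilon T\rfloor$ and $k=(e+1)K$. By \eqref{eq-middle},
$$
M_k\le N^{3\varepsilon T-K/2}<1.
$$
As $M_k$ is an integer, it is zero.

Since $rk\le T/4$, it follows that
$$
z_t=\sum_\lambda\lambda^tZ_\lambda(t)\qquad(T/4\le t\le3T/4).
$$
Here $\lambda$ runs over the nonzero roots of $\chi$, the $Z_\lambda$ lie in $\Qb[t]^d$, and each coordinate has order at most $T/4$. Some $Z_\lambda$ is nonzero, because $z_t\ne0$.

Substitute this expression into $z_{t+1}-B(n+t)z_t$ and clear the denominator of $B$. Each coordinate becomes an exponential polynomial of order at most $T/4+O(1)$ which vanishes at $T/2+O(1)$ consecutive integers. It is therefore identically zero. Hence
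$$
\lambda Z_\lambda(t+1)=B(n+t)Z_\lambda(t)
$$
identically in $t$, for every $\lambda$. A nonzero $Z_\lambda(x-n)$ now gives an exponential solution of $B$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-height}}

\begin{proof}
Multiplication by $Q(m)/Q(n)$ changes heights by $O_Q(\log N)=o(\tau)$. So if the assertion holds for $Q=1$ with $\Lambda$ and $\gamma$, it holds for every $Q$ with $2\Lambda$ and $\gamma/4$. We take $Q=1$ and write $T=m-n$.

Suppose that $A$ is of type II. Then \eqref{eq-upper} holds with a constant $\Lambda$. Let $\lambda$ be an eigenvalue independent of $b$, and let $\phi$ be a left eigenvector with entries in $\Q(\lambda)$. The conjugates of $\phi$ form a basis, so $\phi w\ne0$ for nonzero rational $w$. We have
$$
b^s\lambda^T=\frac{\phi\,b^sA^Tw}{\phi w}.
$$
Lemma~\ref{lem-weil} gives $T\ll\hgt(w)+\hgt(b^sA^Tw)+1$, which proves \eqref{eq-lower}.

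Suppose now that $A$ is of type I. Then \eqref{eq-upper} holds with $\Lambda\asymp\log N$. It is enough to show, for a small fixed $\delta$, that the left side of \eqref{eq-lower} is at least $\delta T\log N$. Assume the contrary. The implied constants below do not depend on $\delta$.

Put $w_t=A(n+t,n)w$. Fix a prime $p\mid b$, and let $\nu(x)$ be the least $p$-adic valuation of a coordinate of $x$. For nonzero rational $x$ we have $|\nu(x)|\ll\hgt(x)$. The product $\prod_{0\le i<T}f(n+i)$ clears the denominators of both $A(m,n)$ and its inverse. By Lemma~\ref{lem-gcd},
$$
|\nu(w_T)-\nu(w_0)|\ll T\log T\le\delta T\log N.
$$
Since $\nu(w_0)$ and $\nu(b^sw_T)$ are also $O(\delta T\log N)$, we obtain $|s|\ll\delta T\log N$. Consequently
$$
\hgt(w_0)+\hgt(w_T)\ll\delta T\log N.
$$

Let $D$ be the product of the denominators of $w_0$ and $w_T$. Running the system from either endpoint shows that the denominator of $Dw_t$ divides both products in \eqref{eq-gcd}. Therefore
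$$
z_t=DJ_TF(n+t)w_t\in\Z^d\setminus\{0\},\qquad|z_0|,|z_T|\le N^{O(\delta T)}.
$$
These vectors solve the system with matrix $B(x)=F(x+1)A(x)/F(x)$. This matrix has no exponential solution, since division by $F$ would give one for $A$. For small $\delta$, this contradicts Lemma~\ref{lem-integral}.
\end{proof}

\section{A branching argument for digits}\label{sec-branch}

\subsection{Truncations}

Let $v\in\mathbb R^d$, let $h$ be a positive integer, and let $i\le j$ be integers. We call $x\in\mathbb R^d$ an \emph{$h$-truncation of $v$ on $[i,j]$} if
$$
|x|\le b^{i+h}\qquad\text{and}\qquad q(v-x)\in b^j\Z^d\quad\text{for some integer }1\le q\le b^h.
$$
Informally, the digits of $v$ in these positions look like those of a fraction with small denominator. A truncation remains one if the interval is shortened or $h$ is increased.

An integer $y$ is \emph{$h$-regular} for $v$ if $v$ has an $h$-truncation on $[y-3h,y+3h]$. Otherwise $y$ is \emph{$h$-singular}.

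\begin{lemma}\label{lem-trunc}
The following statements hold.
\begin{enumerate}
\item[(a)] If $j-i\ge3h+2$, then $v$ has at most one $h$-truncation on $[i,j]$.
\item[(b)] If $x$ is an $h$-truncation of $v$ on $[i,j]$ and $M$ is a rational matrix with $\hgt(M)\le h'$, then $Mx$ is an $(h+h')$-truncation of $Mv$ on $[i,j]$.
\item[(c)] If every integer in $[i,j]$ is $h$-regular, then $v$ has an $h$-truncation on $[i,j]$.
\item[(d)] If $v\ne0$ and $h\ge2$, then $y=\lfloor\log_b|v|\rfloor$ is $h$-singular.
\end{enumerate}
\end{lemma}

\begin{proof}
For two truncations, $q_1q_2(x_1-x_2)$ lies in $b^j\Z^d$ and has norm at most $2b^{i+3h}<b^j$. This gives (a). For (b), multiply $q$ by the denominator of $M$.

In (c), the intervals attached to consecutive integers overlap in an interval of length $6h-1\ge3h+2$. By (a), all their truncations are equal. The first interval supplies the bound on $|x|$, and the last supplies the divisibility.

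In (d), a truncation would satisfy $|x|\le b^{y-2h}<|v|$. Then $q(v-x)$ would be a nonzero element of $b^{y+3h}\Z^d$ of norm at most $2b^{y+1+h}$, which is impossible.
\end{proof}

\subsection{The induction over scales}

We call $\mathcal D\subset\Z$ a \emph{marking} of $v$ if it meets every interval on which $v$ has no $1$-truncation. We need two examples.

First, let $v\in\Z^d$ and choose a shortest representation of each coordinate by terms $\pm b^a$. No exponent is used more than $b-1$ times in a coordinate. If no exponent lies in $[i,j]$, the terms with exponent below $i$ form a $1$-truncation, with $q=1$. So the exponents form a marking with at most $L_b(v)$ elements.

Second, let $v\in\mathbb R^d$ and expand the absolute value of each coordinate as $\sum_ad_ab^a$. Mark $a$ if $d_a\ne d_{a+1}$ in some coordinate. If $[i,j]$ contains no mark, each coordinate is within $b^i$ of an element of $b^j(b-1)^{-1}\Z$. So the positions of digit changes form a marking.

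\begin{proposition}\label{prop-branch}
Let $A,Q,N,\Lambda,\gamma,\delta$ be as in Proposition~\ref{prop-height}, and put
$$
R=\lceil700/\gamma\rceil,\qquad T_k=R^k\tau,\qquad h_k=2\Lambda T_k.
$$
Let $v_n\in\mathbb R^d\setminus\{0\}$ satisfy $v_m=A_Q(m,n)v_n$ on $[N,2N]$, and let $\mathcal D_n$ be a marking of $v_n$. Suppose that $T_k\le N^\delta$. Let $K_n$ be the number of elements of $\mathcal D_n$ within $21h_k$ of $\log_b|v_n|$. Then $K_n\ge1$ for $N\le n\le2N$, and
\begin{equation}\label{eq-harmonic}
\sum_{N\le n\le2N}\frac1{K_n}\le3N\Bigl(\frac34\Bigr)^k.
\end{equation}
\end{proposition}

\begin{proof}
A \emph{window of level $k$} is a set of $T_k$ consecutive integers in $[N,2N]$. By \eqref{eq-upper},
\begin{equation}\label{eq-window}
\hgt\bigl(A_Q(m,n)\bigr)\le h_k/2
\end{equation}
for $m,n$ in such a window. Put
$$
\kappa_n(y,k)=\#\bigl(\mathcal D_n\cap[y-20h_k,y+20h_k]\bigr).
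$$
We prove the following claim by induction on $k$. If $W$ is a window of level $k$, and $y$ is $h_k$-singular for $v_{n_0}$ for some $n_0\in W$, then
\begin{equation}\label{eq-claim}
\sum_{n\in W}\frac1{\kappa_n(y,k)}\le\Bigl(\frac34\Bigr)^kT_k.
\end{equation}

Write $h=h_k$. By \eqref{eq-window} and Lemma~\ref{lem-trunc}(b), for every $n\in W$,
\begin{equation}\label{eq-none}
v_n\text{ has no $(h/2)$-truncation on }[y-3h,y+3h].
\end{equation}
In particular $\kappa_n(y,k)\ge1$. This proves \eqref{eq-claim} for $k=0$.

Let $k\ge1$ and $g=h_{k-1}=h/R$. By \eqref{eq-none} and Lemma~\ref{lem-trunc}(c), for each $n\in W$ we can choose an integer $y_n\in[y-3h,y+3h]$ which is $g$-singular for $v_n$. Call $n$ \emph{isolated} if every $g$-singular integer for $v_n$ in $[y-12h,y+12h]$ is within $40g$ of $y_n$. We show that the isolated $n$ lie close together.

For isolated $n$, Lemma~\ref{lem-trunc}(c) gives $g$-truncations $x_n^-$ and $x_n^+$ of $v_n$ on
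$$
[y-12h,\,y_n-41g]\qquad\text{and}\qquad[y_n+41g,\,y+12h],
$$
respectively. Put $w_n=x_n^+-x_n^-$. If $w_n=0$, then $x_n^+$ is a $g$-truncation on all of $[y-12h,y+12h]$, contrary to \eqref{eq-none}. So $w_n\ne0$. Also $|w_n|\le2b^{y_n+42g}$, and $qw_n\in b^{y_n-41g}\Z^d$ for some $1\le q\le b^{2g}$. Thus $w_n$ is rational and
\begin{equation}\label{eq-short}
\hgt\bigl(b^{41g-y_n}w_n\bigr)\le86g.
\end{equation}

Let $n<m$ both be isolated. Since $41g\le h$ and $g+h/2\le h$, both $A_Q(m,n)x_n^-$ and $x_m^-$ are $h$-truncations of $v_m$ on $[y-12h,y-4h]$. By Lemma~\ref{lem-trunc}(a) they are equal. The same argument on $[y+4h,y+12h]$ applies to $x^+$. Hence
$$
w_m=A_Q(m,n)w_n.
$$
By \eqref{eq-lower} and \eqref{eq-short}, either $m-n<\tau$ or $\gamma\Lambda(m-n)\le172g$. In both cases
$$
m-n\le344\,T_{k-1}/\gamma.
$$

Split $W$ into $R$ windows $W'$ of level $k-1$. At most $344/\gamma+2\le R/2$ of them contain an isolated integer. Put $\Phi=(3/4)^{k-1}T_{k-1}$.

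For any $W'$, choose $n\in W'$. We have $\kappa_m(y,k)\ge\kappa_m(y_n,k-1)$ for all $m\in W'$. By induction, $W'$ contributes at most $\Phi$ to \eqref{eq-claim}.

If $W'$ contains no isolated integer, then $v_n$ has a second $g$-singular integer $y'\in[y-12h,y+12h]$ with $|y'-y_n|>40g$. The intervals of radius $20g$ about $y_n$ and $y'$ are disjoint and lie in $[y-20h,y+20h]$. Therefore, for $m\in W'$,
$$
\frac1{\kappa_m(y,k)}\le\frac1{\kappa_m(y_n,k-1)+\kappa_m(y',k-1)}
\le\frac14\Bigl(\frac1{\kappa_m(y_n,k-1)}+\frac1{\kappa_m(y',k-1)}\Bigr).
$$
By induction, such a window contributes at most $\Phi/2$. The total is at most $3R\Phi/4$, which proves \eqref{eq-claim}.

Finally, in any window $W$ of level $k$, choose $n_0\in W$ and take $y=\lfloor\log_b|v_{n_0}|\rfloor$. This integer is $h_k$-singular by Lemma~\ref{lem-trunc}(d). By \eqref{eq-window}, it is within $h_k$ of $\log_b|v_n|$ for all $n\in W$. So $K_n\ge\kappa_n(y,k)$. Covering $[N,2N]$ by windows of total size at most $3N$ gives \eqref{eq-harmonic}.
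\end{proof}

\subsection{Proof of Theorem~\ref{thm-real}}

\begin{proof}
Let $A$ be the companion matrix of \eqref{eq-rec}. It is of type I, and the vectors $v_n=(u_n,\dots,u_{n+d-1})$ are nonzero for large $n$. Apply Proposition~\ref{prop-branch} with $Q=1$, marking the digit changes, and with the largest $k$ such that $T_k\le N^{\delta\varepsilon/2}$.

Since $\Lambda\ll\log N$, we have $21h_k+1\le N^\varepsilon$ for large $N$. So every change counted by $K_n$ is among the first $n^\varepsilon$ significant digits of the coordinate where it occurs. Also $(3/4)^k\le N^{-2c\varepsilon}$ for large $N$, where $c>0$ depends only on $\gamma$ and $\delta$. By \eqref{eq-harmonic}, only $O(N^{1-c\varepsilon})$ integers $n\in[N,2N]$ have $K_n<dn^{c\varepsilon}$. Summing over dyadic intervals completes the proof.
\end{proof}

\section{Sequences of integers}\label{sec-integer}

In this section two sequences are identified if they agree for all large $n$. Rational functions then act on sequences by multiplication, and $S$ is bijective.

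Let $u$ be a P-recursive integer sequence, and let $M$ be the $\Q(x)$-span of $u,Su,S^2u,\dots$. Its dimension $d$ is the least order of a recurrence for $u$. The coordinates of
$$
v_n=(u_n,\dots,u_{n+d-1})
$$
form a basis of $M$. Both remaining theorems follow from the next estimate.

\begin{proposition}\label{prop-vector}
Suppose that there is no $q$ for which all the subsequences $(u_{qn+r})$, $0\le r<q$, have the form \eqref{eq-sparse}. There is $\eta\in(0,1)$ such that, for every nonzero $Q\in\Z[x]$ and all large $N$,
\begin{equation}\label{eq-vector}
\sum_{N\le n\le2N}\frac1{L_b(Q(n)v_n)}\ll_QN^{1-\eta}.
\end{equation}
\end{proposition}

It is essential that $\eta$ does not depend on $Q$. We deduce the theorems before proving the proposition.

\begin{proof}[Proof of Theorem~\ref{thm-block}]
The order of the given recurrence is at least $\dim M$, so we may assume that it equals $\dim M$. Take $Q=1$ and $c=\eta/2$. By \eqref{eq-vector}, there are $O(N^{1-c})$ integers $n\in[N,2N]$ with $L_b(v_n)\le dn^c$. Now sum over dyadic intervals.
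\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The remark after \eqref{eq-sparse} shows that (ii) implies (i). Assume (i). Then $d\ge1$, and we argue by induction on $d$.

Suppose first that, for some $q\ge1$, the sequences
\begin{equation}\label{eq-basis}
u,\ S^qu,\ \dots,\ S^{(d-1)q}u
\end{equation}
are linearly dependent over $\Q(x)$. This cannot happen if $d=1$. Each subsequence $(u_{qn+r})$, $0\le r<q$, satisfies (i) and a recurrence of order less than $d$. By induction it satisfies (ii) with some exponent $c_r$. Then (ii) holds for $u$ with any positive $c<\min_rc_r$.

Suppose instead that \eqref{eq-basis} is a basis of $M$ for every $q$. Take $c=\eta/2$. Assume that, for some $Q$, the set
$$
E=\{n\mid L_b(Q(n)u_n)<n^c\}
$$
has positive upper density. Choose $q$ by Lemma~\ref{lem-sz}. There are a nonzero $Q_1\in\Z[x]$ and a matrix $G$ over $\Z[x]$ with
$$
Q_1(n)v_n=G(n)\bigl(Q(n+iq)u_{n+iq}\bigr)_{0\le i<d}.
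$$
By \eqref{eq-weight}, we have $L_b(Q_1(n)v_n)\ll n^c\log n$ on a set of positive upper density. But \eqref{eq-vector}, applied with $Q_1$, shows that this set has $O(N^{1-c}\log N)$ elements in $[N,2N]$. This contradiction proves (ii).
\end{proof}

\subsection{Removing exponential solutions}

It remains to find a system of type I or II inside $M$. Let $\mathcal E$ be the set of sequences
$$
g_n=\sum_iR_i(n)\lambda_i^n,\qquad R_i\in\Qb(x),
$$
where the sum is finite and the $\lambda_i\in\Qb^{\,*}$ are distinct. A \emph{pole} of $g$ is a finite pole of some $R_i$.

Call a sequence $z$ \emph{tame} if there are a number field $K$, a nonzero $P\in K[x]$ and a positive integer $D$ such that $P(n)z_n\in\mathcal O_K[1/D]$ for all large $n$. Tame sequences are preserved by addition, shifts and multiplication by elements of $\mathcal E$. All elements of $M$ and of $\mathcal E$ are tame.

\begin{lemma}\label{lem-tame}
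The following statements hold.
\begin{enumerate}
\item[(a)] An integer sequence in $\mathcal E$ has no poles.
\item[(b)] If $z$ is tame and $(S-\mu)z\in\mathcal E$ for some $\mu\in\Qb^{\,*}$, then $z\in\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha$ be a pole of $g\in\mathcal E$, and let $j$ be its largest order in the $R_i$. The values $c_i$ of $(x-\alpha)^jR_i(x)$ at $\alpha$ are not all zero. Choose $n_0$ with $\sum_ic_i\lambda_i^{n_0}\ne0$.

Work in a number field containing all the data. Let $p$ be a sufficiently large prime which splits completely, and let $\mathfrak p\mid p$. There are arbitrarily large integers $n$ with
$$
n\equiv\alpha\pmod{\mathfrak p},\qquad n\equiv n_0\pmod{p-1}.
$$
For these $n$,
$$
(n-\alpha)^jg_n\equiv\sum_ic_i\lambda_i^{n_0}\not\equiv0\pmod{\mathfrak p},
$$
so $g_n$ is not $\mathfrak p$-integral. This proves (a).

For (b), multiply $z_n$ by $\mu^{-n}$ to reduce to $\mu=1$. Put $g=(S-1)z$. We normalize $g$ as in Abramov's method of summation \cite{Abramov}. Every exponential polynomial over $\Qb$ lies in $(S-1)\mathcal E$, and every element of $\mathcal E$ is congruent to its shifts modulo $(S-1)\mathcal E$. Using partial fractions, we may therefore subtract an element of $\mathcal E$ from $z$ so that all $R_i$ vanish at infinity and no two distinct poles of $g$ differ by an integer.

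If now $g=0$, then $z$ is constant and we are done. Otherwise $g$ has a pole $\alpha$. Let $P$ be as in the definition of tameness for $z$, and fix a positive integer $H$ with $P(\alpha-H)P(\alpha+H+1)\ne0$. Choose $\mathfrak p$ and $n$ as above. In the identity
$$
z_{n+H+1}-z_{n-H}=\sum_{|i|\le H}g_{n+i},
$$
the left side is $\mathfrak p$-integral when $p$ is large. So is $g_{n+i}$ for $i\ne0$, since $\alpha+i$ is not a pole. But $g_n$ is not $\mathfrak p$-integral, a contradiction.
\end{proof}

\begin{lemma}\label{lem-subsystem}
Under the hypothesis of Proposition~\ref{prop-vector}, there is a nonzero vector $v'$ with coordinates in $M$ which solves a system of type I or II.
\end{lemma}

\begin{proof}
Suppose that $u\notin\mathcal E$. Among the $\Q(x)$-subspaces of $M$ which are stable under $S$ and are not contained in $\mathcal E$, choose one, $M'$, of least dimension. Let the coordinates of $v'$ be a basis of $M'$. Their shifts are again linearly independent, so $Sv'=Av'$ with $A$ invertible over $\Q(x)$.

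Assume that $A$ has an exponential solution $(\lambda,R)$. Sending the coordinates of $v'$ to those of $\lambda^nR(n)$ defines a nonzero $\Q(x)$-linear map $\phi\colon M'\to\mathcal E$ which commutes with $S$. By minimality, $\ker\phi\subset\mathcal E$.

Let $\pi$ be the minimal polynomial of $\lambda$ over $\Q$. For $z\in M'$, choose a nonzero $P\in\Q[x]$ such that $P\phi(z)$ is $\lambda^n$ times a polynomial. For large $k$,
$$
\pi(S)^k(Pz)\in\ker\phi\subset\mathcal E.
$$
Factor $\pi^k$ into linear factors and apply Lemma~\ref{lem-tame}(b) to each in turn. This gives $z\in\mathcal E$. Hence $M'\subset\mathcal E$, a contradiction. So $A$ is of type I.

Now suppose that $u\in\mathcal E$. By Lemma~\ref{lem-tame}(a), $u$ is an exponential polynomial. Let $\Pi\in\Q[X]$ be the monic polynomial of least degree with $\Pi(S)u=0$. Its roots are nonzero.

If every root of $\Pi$ is multiplicatively dependent on $b$, choose $q$ such that all their $q$th powers are integral powers of $b$. Then $u_{qn+r}=\sum_iP_i(n)b^{k_in}$ with distinct $k_i\in\Z$. By uniqueness and Galois invariance, $P_i\in\Q[x]$. The sum of the terms with $k_i<0$ tends to zero and has bounded denominator, so it vanishes. This gives \eqref{eq-sparse} for every $r$, contrary to the hypothesis.

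Thus $\Pi$ has an irreducible factor $\pi$ with a root independent of $b$. The sequence $y=(\Pi/\pi)(S)u$ is nonzero, lies in $M$, and satisfies $\pi(S)y=0$. The vector $v'_n=(y_n,\dots,y_{n+\deg\pi-1})$ solves a system of type II.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-vector}}

\begin{proof}
Take $v'$ from Lemma~\ref{lem-subsystem}. Its system is invertible, so $v'_n\ne0$ for all large $n$. There are a nonzero $Q_0\in\Z[x]$ and a matrix $G$ over $\Z[x]$ with $Q_0(n)v'_n=G(n)v_n$. The vectors
$$
z_n=Q(n)Q_0(n)v'_n
$$
are therefore integral, and \eqref{eq-weight} gives
$$
L_b(z_n)\ll L_b(Q(n)v_n)\log n.
$$

Apply Proposition~\ref{prop-branch} to $z_n$, with the polynomial $QQ_0$ and the marking given by shortest representations. Take the largest $k$ with $T_k\le N^\delta$. For large $N$,
$$
\Bigl(\frac34\Bigr)^k\le N^{-2\eta},\qquad\text{where}\quad\eta=\frac{\delta\log(4/3)}{3\log R}.
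$$
Since $K_n\le L_b(z_n)$, it follows from \eqref{eq-harmonic} that
$$
\sum_{N\le n\le2N}\frac1{L_b(Q(n)v_n)}\ll N^{1-2\eta}\log N\ll N^{1-\eta}.
$$
The constants $\delta$ and $R$ depend only on $b$ and the system for $v'$. Hence $\eta$ is independent of $Q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abramov} S. A. Abramov, The rational component of the solution of a first-order linear recurrence relation with a rational right side, \emph{USSR Comput. Math. Math. Phys.} \textbf{15} (1975), 216--221.

\bibitem{BNZ} J. P. Bell, K. D. Nguyen and U. Zannier, D-finiteness, rationality, and height, \emph{Trans. Amer. Math. Soc.} \textbf{373} (2020), 4889--4906.

\bibitem{Bezivin} J.-P. B\'ezivin, Une g\'en\'eralisation du th\'eor\`eme de Skolem--Mahler--Lech, \emph{Quart. J. Math. Oxford} \textbf{40} (1989), 133--138.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

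\bibitem{CLRZ} J. Cilleruelo, F. Luca, J. Ru\'e and A. Zumalac\'arregui, On the sum of digits of some sequences of integers, \emph{Cent. Eur. J. Math.} \textbf{11} (2013), 188--195.

\bibitem{Eggleston} H. G. Eggleston, On closest packing by equilateral triangles, \emph{Proc. Cambridge Philos. Soc.} \textbf{49} (1953), 26--30.

\bibitem{ES} P. Erd\H{o}s and J. L. Selfridge, The product of consecutive integers is never a power, \emph{Illinois J. Math.} \textbf{19} (1975), 292--301.

\bibitem{KL} A. Knopfmacher and F. Luca, Digit sums of binomial sums, \emph{J. Number Theory} \textbf{132} (2012), 324--331.

\bibitem{Luca} F. Luca, The number of non-zero digits of $n!$, \emph{Canad. Math. Bull.} \textbf{45} (2002), 115--118.

\bibitem{LS1} F. Luca and I. E. Shparlinski, On the $g$-ary expansions of Ap\'ery, Motzkin, Schr\"oder and other combinatorial numbers, \emph{Ann. Comb.} \textbf{14} (2010), 507--524.

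\bibitem{LS2} F. Luca and I. E. Shparlinski, On the $g$-ary expansions of middle binomial coefficients and Catalan numbers, \emph{Rocky Mountain J. Math.} \textbf{41} (2011), 1291--1301.

\bibitem{Methfessel} C. Methfessel, On the zeros of recurrence sequences with non-constant coefficients, \emph{Arch. Math.} \textbf{74} (2000), 201--206.

\bibitem{Polya} G. P\'olya, \"Uber ganzwertige ganze Funktionen, \emph{Rend. Circ. Mat. Palermo} \textbf{40} (1915), 1--16.

\bibitem{Sanna} C. Sanna, On the sum of digits of the factorial, \emph{J. Number Theory} \textbf{147} (2015), 836--841.

\bibitem{SS} H. G. Senge and E. G. Straus, PV-numbers and sets of multiplicity, \emph{Period. Math. Hungar.} \textbf{3} (1973), 93--100.

\bibitem{Stanley} R. P. Stanley, Differentiably finite power series, \emph{European J. Combin.} \textbf{1} (1980), 175--188.

\bibitem{Stewart} C. L. Stewart, On the representation of an integer in two different bases, \emph{J. Reine Angew. Math.} \textbf{319} (1980), 63--72.

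\bibitem{Szemeredi} E. Szemer\'edi, On sets of integers containing no $k$ elements in arithmetic progression, \emph{Acta Arith.} \textbf{27} (1975), 199--245.

\end{thebibliography}

\end{document}
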